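# A short proof of the replica formula for linear estimation with rotationally invariant designs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Li, Fan, Sen and Wu proved the replica predictions for the mutual information, the minimum mean squared error (MMSE) and the TAP equations in Bayesian linear regression with a rotationally invariant design, at high temperature. We give a much shorter proof of all three results. The MMSE matrix obeys the same differentiation rule as a resolvent. One integration by parts over the Haar measure therefore gives a scalar first-order equation for the limiting mutual information, and the replica formula is its solution. The same argument gives the mutual information at every temperature.

## 1. Results

We observe $y=Ax+\varepsilon\in\mathbb R^m$, where $m=m(n)$, the signal $x\in\mathbb R^n$ has i.i.d. entries with law $\pi$, and $\varepsilon$ is standard Gaussian. The design has singular value decomposition $A=Q^\top DO$, with $Q,D$ deterministic and $O$ Haar distributed on $SO(n)$. The variables $O,x,\varepsilon$ are independent. Put $M=A^\top A$. We assume:

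* **(A1)** $\|M\|$ is bounded in $n$, and the spectral law of $M$ converges weakly to some $\mu\ne\delta_0$.
* **(A2)** $\pi$ has mean $0$, variance $\rho>0$ and a finite fourth moment.

Let $d_*$ be the mean of $\mu$, and let $d_-,d_+$ be the endpoints of its support. Define
$$G(\omega)=\int\frac{d\mu(\lambda)}{\omega+\lambda}\quad(\omega>-d_-),\qquad R(v)=G^{-1}(v)-\frac1v\quad(v\text{ in the range of }G).$$
For the scalar channel $\mathsf Y=\mathsf X+\mathsf Z/\sqrt\gamma$, with independent $\mathsf X\sim\pi$ and $\mathsf Z\sim\mathcal N(0,1)$, put
$$\psi(\gamma)=2I(\mathsf X;\mathsf Y),\qquad \operatorname{mmse}(\gamma)=\mathbb E\operatorname{Var}(\mathsf X\mid\mathsf Y),\qquad f(r,\gamma)=\mathbb E[\mathsf X\mid \mathsf Y=r].$$
A *fixed point* is a pair $(v,\gamma)$ of positive numbers with $v=\operatorname{mmse}(\gamma)$ and $\gamma=-R(v)$. The replica-symmetric potential is
$$i_{\rm RS}(v,\gamma)=\frac12\Big(\psi(\gamma)-\gamma v-\int_0^vR(s)\,ds\Big).$$
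Let $\hat x=\mathbb E[x\mid y,A]$. Let $i_n=\frac1nI(x;y)$, computed for the realized $A$, and let $\operatorname{mmse}_n=\frac1n\mathbb E[|x-\hat x|^2\mid A]$.

**Theorem.** *Assume (A1) and (A2). The limits below hold almost surely as $n\to\infty$.*

**(a)** *The potential attains its minimum over the set of fixed points, and $i_n$ converges to this minimum.*

**(b)** *If the minimizing fixed point $(v_*,\gamma_*)$ is unique, then $\operatorname{mmse}_n\to v_*$.*

**(c)** *If in addition $f(\cdot,\gamma_*)$ is Lipschitz, then, with $f$ applied entrywise,*
$$\operatorname{tap}_n:=\frac1n\mathbb E\Big[\big|\hat x-f\big(\hat x+\gamma_*^{-1}A^\top(y-A\hat x),\,\gamma_*\big)\big|^2\,\Big|\,A\Big]\to0 .$$

**(d)** *Suppose that $\operatorname{Var}(\mathsf X\mid\mathsf Y=r)\le V$ for all $r$ and $\gamma$, and that $(d_+-d_-)V<1$. Then there is exactly one fixed point and $f(\cdot,\gamma_*)$ is Lipschitz, so (a)–(c) all apply.*

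### Previous results

The formula in (a) was predicted by Takeda, Uda and Kabashima [TUK] and by Tulino, Caire, Verdú and Shamai [TCVS]. For i.i.d. Gaussian designs it was proved in [RP] and [BMDK]. Barbier, Macris, Maillard and Krzakala [BMMK] stated the general conjecture and proved it for a class of designs with an i.i.d. Gaussian right factor. The TAP equations were derived nonrigorously in [MFC].

For general spectra, the best result I know is that of Li, Fan, Sen and Wu [LFSW], and I know of no other proof of it. They prove (a)–(c) when $\mu$ is supported in $[d_*-\mathfrak e,d_*+\mathfrak e]$ with $\mathfrak e$ sufficiently small. They condition on the iterates of Vector AMP and compute two conditional moments of a truncated partition function, using spherical integrals and large deviations. They then analyze perturbatively two variational problems whose dimension grows with the number of iterates.

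For the related orthogonally invariant spin glass, which has no planted signal, [FMWW] gives a dynamical proof under an explicit high-temperature condition. The preprint [OA] announces a formula for the Ising pressure at all temperatures. Neither is used here.

### What is new

The Theorem contains the three main theorems of [LFSW] at full strength. Their Assumptions 1.1–1.3 imply (A1) and (A2). Their Assumption 1.3, with $k=1$, $\Gamma=-\gamma/2$ and $z=\gamma r$, gives the variance bound in (d), with $V$ depending only on their constant $\mathfrak C$. Since $d_+-d_-\le2\mathfrak e$, their Theorems 1.8, 1.10 and 1.11 follow with the explicit threshold $\mathfrak e_0=1/(2V)$. Their $\eta_*^{-1}$ is our $v_*$. Part (a) also proves the all-temperature conjecture recorded in their Remark 1.9.

The proof uses no message passing, spherical integrals, large deviations, second-moment method or truncation. Beyond elementary analysis and probability, it needs only the four standard facts in Section 2. The key step is Lemma 1, which applies to the posterior covariance the argument that Pastur and Vasilchuk [PVa] applied to resolvents.

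Other ingredients adapt known ideas. The Hamilton–Jacobi approach to inference follows Mourrat [Mo]. Lemma 4 uses a formula of Hopf type and the Douglis–Kruzhkov uniqueness argument (see [Ev, §3.3]). Deducing concentration of overlaps from concentration of the free energy is standard [KM, Ba]. The final Pythagoras step for (c) is also used in [LFSW].

## 2. Notation and standard facts

We write $\operatorname{tr}=\frac1n\operatorname{Tr}$ and $[X,Y]=XY-YX$. The norms $|\cdot|$, $\|\cdot\|$, $\|\cdot\|_F$ are Euclidean, operator and Frobenius. A scalar added to a matrix means a multiple of the identity. The letter $K$ denotes constants independent of $n$.

For the sake of part (c), we allow $x_1$ to have any law $\nu\in\{\pi,\delta_0,\mathcal N(0,\rho)\}$. The other coordinates keep the law $\pi$. All four lemmas hold for each choice of $\nu$.

For a matrix $N\succeq0$, the *observation at $N$* is $b=Nx+N^{1/2}z$, where $z$ is an independent standard Gaussian vector. If $\Pi$ is the law of $x$, the posterior is
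$$Z^{-1}\exp\big(b\cdot\sigma-\tfrac12\sigma^\top N\sigma\big)\,\Pi(d\sigma).$$
Let $\hat x$ and $C$ be its mean and covariance. For fixed $N$, put $\mathcal I(N)=I(x;b)$ and $\Sigma(N)=\mathbb EC$.

The sufficient statistic $A^\top y$ is an observation at $M$. So for $\nu=\pi$ we have $i_n=\mathcal I(M)/n$ and $\operatorname{mmse}_n=\operatorname{tr}\Sigma(M)$. Similarly, given observations at $N$ and $N'$ with independent noises, their sum is sufficient and is an observation at $N+N'$.

**(T1) Gaussian channel calculus** ([PVe]; [PP, Theorem 2]). Along a $C^1$ curve of matrices $N\succ0$,
$$\dot{\mathcal I}=\tfrac12\operatorname{Tr}(\dot N\Sigma),\qquad \dot\Sigma=-\mathbb E[C\dot NC].$$
These formulas extend to curves with $N\succeq0$: integrate them along $N+\epsilon$ and let $\epsilon\downarrow0$. Indeed, $0\le\mathcal I(N+\epsilon)-\mathcal I(N)\le\mathcal I(\epsilon I)\to0$, the matrix $C$ is continuous in $N$ for fixed $(x,z)$, and $\|C\|^2\le\mathbb E[|x|^4\mid b]$ is uniformly integrable.

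In particular, $\mathcal I$ is concave and $\Sigma$ is decreasing in the semidefinite order. In dimension one, $\psi'=\operatorname{mmse}>0$ and $\psi''=-\mathbb E[\operatorname{Var}(\mathsf X\mid\mathsf Y)^2]<0$.

**(T2) Gaussian extremality.** Comparison with the linear estimator $(N+\rho^{-1})^{-1}b$ gives $\Sigma(N)\preceq(N+\rho^{-1})^{-1}$. Since Gaussians maximize entropy, $2I(\xi;\xi+z)\le\log\det(I+\operatorname{Cov}\xi)$ for every square-integrable $\xi$ independent of $z$.

**(T3) Efron–Stein** [BLM, Theorem 3.1]. Let $\xi$ have independent coordinates, and obtain $\xi^{(j)}$ by replacing $\xi_j$ with an independent copy $\xi_j'$. For square-integrable $F(\xi)$, we have $\operatorname{Var}F(\xi)\le\sum_j\mathbb E(F(\xi)-F(\xi^{(j)}))_+^2$.

**(T4) Concentration on $SO(n)$** (Gromov–Milman; [AGZ, Theorem 4.4.27]). If $n\geq3$ and $F$ is $1$-Lipschitz for $\|\cdot\|_F$, then $\mathbb P(|F(O)-\mathbb EF(O)|\ge s)\le2e^{-cns^2}$, with $c>0$ universal.

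From now on $N$ is a bounded nonnegative function of $M$, and $\mathbb E$ also averages over $O$. By (T1) and (T2), $\mathcal I(N)$ is $K\sqrt n$-Lipschitz in $O$. Hence (T4) gives
$$\operatorname{Var}\mathcal I(N)\le K. \tag{1}$$
Also, $|x|^2/n\to\rho$ in $L^2$ and $\operatorname{tr}C\le\mathbb E[|x|^2/n\mid O,b]$. So the variables $(\operatorname{tr}C)^2$ are uniformly integrable.

For $t,h\ge0$, take $N=tM+h$ and define
$$u_n(t,h)=\frac2n\mathbb E\,\mathcal I(tM+h),\qquad\text{so that}\qquad \partial_tu_n=\mathbb E\operatorname{tr}(MC),\quad\partial_hu_n=\mathbb E\operatorname{tr}C .$$
These functions are concave, nondecreasing and uniformly Lipschitz, and $u_n(0,h)\to\psi(h)$. By Arzelà–Ascoli, every subsequence has a further subsequence converging locally uniformly to some $u$. We work along such a subsequence until Lemma 4 identifies $u$.

## 3. A Haar identity and a concentration lemma

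**Lemma 1.** *Let $N=tM+h$. Let $J=tM-a$ for some $a\in\mathbb R$, and let $P$ be any function of $M$. Then*
$$\mathbb E\Big[\operatorname{tr}(PC)\,I-\operatorname{tr}(JC)\,PC-\operatorname{tr}(C)\,(P-PCJ)\Big]=\frac1n\mathbb E\Big[[C,P]+PC[J,C]\Big].\tag{2}$$

*Proof.* For antisymmetric $\Omega$, the matrix $e^{s\Omega}Me^{-s\Omega}$ has the same law as $M$. Substituting it for $M$ therefore leaves $\mathbb E[P\,\Sigma(N)]$ unchanged. Differentiate at $s=0$, using (T1) and $[\Omega,N]=[\Omega,J]$:
$$0=\mathbb E\big[[\Omega,P]C-PC[\Omega,J]C\big]=\mathbb E\big[\Omega PC-P\Omega C-PC\,\Omega\,JC+PCJ\,\Omega\,C\big].$$
Take $\Omega=\Omega_{jk}=e_je_k^\top-e_ke_j^\top$, apply the identity to $e_k$, and sum over $k$. For any matrices $X,Y$,
$$\sum_kX\Omega_{jk}Ye_k=(X\operatorname{Tr}Y-XY^\top)e_j .$$
Since $j$ is arbitrary, we obtain
$$0=\mathbb E\big[\operatorname{Tr}(PC)I-CP-\operatorname{Tr}(C)P+PC-\operatorname{Tr}(JC)PC+PC^2J+\operatorname{Tr}(C)PCJ-PCJC\big].$$
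Divide by $n$ and rearrange. ∎

To use (2), we need the traces to concentrate and the right side to be negligible. The next lemma provides both.

**Lemma 2.** *Fix $t>0$, $h\ge0$ and $N=tM+h$. Let $H=M$ or $H=I$. Suppose that $\mathbb E\operatorname{tr}(HC)$ converges to the right derivative of $u$ at $(t,h)$, in $t$ or in $h$ respectively. If $B$ is a function of $M$ with $0\preceq B\preceq KH$, then in $L^2$,*
$$\operatorname{tr}(BC)-\mathbb E\operatorname{tr}(BC)\to0,\qquad\tfrac1n\|B^{1/2}CB^{1/2}\|\to0 .$$

*Proof.* By scaling, assume $B\preceq H$. Put $\tau=\operatorname{tr}(BC)$ and $\kappa=\frac1n\|B^{1/2}CB^{1/2}\|$.

*Step 1: the information density concentrates.* The log-density of the posterior with respect to the prior, evaluated at $x$, is
$$\iota=\big(\tfrac12x^\top Nx+x^\top N^{1/2}z\big)-\log Z,$$
and $\mathbb E[\iota\mid O]=\mathcal I(N)$. Fix $O$, and let $F$ be either the bracket or $\log Z$, as a function of $\xi=(x,z)$. Then $F$ is convex in each coordinate. Since $\nabla\log Z=(N\hat x,N^{1/2}\hat x)$, in both cases $\mathbb E|\nabla F|^4\le Kn^2$. By (T3), convexity and Cauchy–Schwarz,
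$$\operatorname{Var}F\le\mathbb E\sum_j(\partial_jF)^2(\xi_j-\xi_j')^2\le\big(\mathbb E|\nabla F|^4\big)^{1/2}\Big(\sum_j\mathbb E(\xi_j-\xi_j')^4\Big)^{1/2}\le Kn^{3/2}.$$
Together with (1), this bounds the unconditional variance of $\iota$ by $Kn^{3/2}$.

*Step 2: add a weak observation.* Fix $\delta>0$ and add an observation at $\delta B$ with independent noise. Let $\iota'$ be the resulting information density at $N+\delta B$, and put
$$\Theta=\frac2{\delta n}\mathbb E[\iota'-\iota\mid O,b].$$
Step 1 applies also to $\iota'$, so $\operatorname{Var}\Theta\to0$.

The conditional expectation in $\Theta$ is the mutual information between $x$ and the new observation when $x$ is drawn from the old posterior. Apply (T2), using $\log(1+s)\le\sqrt s$ for the largest eigenvalue and $\log(1+s)\le s$ for the others:
$$\Theta\le\frac1{\delta n}\log\det(I+\delta B^{1/2}CB^{1/2})\le\tau-\kappa+\sqrt{\kappa/(\delta n)} .$$
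On the other hand, (T1), the monotonicity of $\Sigma$ and $B\preceq H$ give
$$\mathbb E\Theta\ge\mathbb E\operatorname{tr}\big(B\,\Sigma(N+\delta H)\big)\ge\mathbb E\tau-\epsilon_n,\qquad \epsilon_n:=\mathbb E\operatorname{tr}\big(H[\Sigma(N)-\Sigma(N+\delta H)]\big).$$
Combining these bounds,
$$\kappa+\mathbb E\tau-\tau\le\epsilon_n+|\Theta-\mathbb E\Theta|+\sqrt{\kappa/(\delta n)} .$$
The last two terms tend to $0$ in $L^1$. Hence
$$\mathbb E\kappa\le\epsilon_n+o(1),\qquad\mathbb E|\tau-\mathbb E\tau|=2\mathbb E(\mathbb E\tau-\tau)_+\le2\epsilon_n+o(1).$$

*Step 3: let $\delta\downarrow0$.* The concave functions $g_n(s)=\frac2n\mathbb E\,\mathcal I(N+sH)$ are restrictions of $u_n$ to a ray, so they converge to some $g$. By hypothesis, $g_n'(0)\to g_+'(0)$. Since $\epsilon_n=g_n'(0)-g_n'(\delta)$, concavity gives
$$\limsup_n\epsilon_n\le g_+'(0)-\frac{g(2\delta)-g(\delta)}\delta ,$$
which tends to $0$ as $\delta\downarrow0$. This proves both limits in $L^1$. They hold in $L^2$ by uniform integrability, because $0\le\kappa\le\tau\le K\operatorname{tr}C$. ∎

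## 4. The mutual information

We use the $R$-transform in the following form. For $s\ge0$ and $w<1$, put
$$q(s,w)=\int\frac{d\mu(\lambda)}{1-w+s\lambda},\qquad\phi(s)=\sup\{w<1:q(s,w)\le1\}.$$
The function $q$ is continuous, jointly convex, strictly decreasing in $s$ and strictly increasing in $w$, with $q(0,0)=1$. So $\phi$ is **concave** and nondecreasing, $\phi(0)=0$, and $\phi(s)>0$ for $s>0$. Jensen's inequality gives $\phi(s)\le d_*s$, so $\phi$ is $d_*$-Lipschitz.

For $s>0$ and $w<1$ we have $q(s,w)=G((1-w)/s)/s$, and hence
$$\phi(s)=w\iff q(s,w)=1\iff R(s)\text{ is defined and equals }-w/s.\tag{3}$$
In particular, $\phi$ takes each value below $1$ at most once. By (T2), $\gamma\operatorname{mmse}(\gamma)<1$. The fixed points are therefore exactly the solutions of
$$v=\psi'(\gamma),\qquad\gamma v=\phi(v).\tag{4}$$

**Lemma 3.** *Let $t>0$ and $h\ge0$, and suppose that $u(\cdot,h)$ is differentiable at $t$. Then every limit point $v$ of $\partial_hu_n(t,h)$ satisfies $t\,\partial_tu(t,h)=\phi(tv)$.*

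*Proof.* Put $J=tM$ and $w=t\,\partial_tu(t,h)$. By concavity, $\mathbb E\operatorname{tr}(JC)\to w$, so Lemma 2 applies with $H=M$. Pass to a subsequence along which $\mathbb E\operatorname{tr}C\to v$. Since $0\le w\le Kv$, the claim holds if $v=0$.

Suppose $v>0$. By (T2), $\mathbb E\operatorname{tr}((N+\rho^{-1})C)\le1$, so $w\le1-v/\rho<1$. Take
$$P=(1-w+vJ)^{-1}$$
and apply $\operatorname{tr}$ to (2):
$$\mathbb E\big[(1-\operatorname{tr}(JC))\operatorname{tr}(PC)+\operatorname{tr}(C)\operatorname{tr}(JPC)-\operatorname{tr}(C)\operatorname{tr}P\big]=\frac1n\mathbb E\big[\operatorname{tr}(PCJC)-\operatorname{tr}(JPC^2)\big].$$
Both traces on the right are nonnegative and at most
$$K\operatorname{tr}(CMC)\le K\|M^{1/2}CM^{1/2}\|\operatorname{tr}C.$$
So the right side tends to $0$ by Lemma 2. The same lemma shows that $\operatorname{tr}(JC)$ and $\operatorname{tr}(JPC)$ concentrate, while $\operatorname{tr}P$ is deterministic. The left side therefore equals
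$$\mathbb E\operatorname{tr}\big((1-w+vJ)PC\big)-v\operatorname{tr}P+o(1)=v\,(1-\operatorname{tr}P)+o(1).$$
Thus $q(tv,w)=\lim\operatorname{tr}P=1$, and (3) finishes the proof. ∎

At interior points where $u$ is differentiable, concavity gives $\partial_hu_n\to\partial_hu$. Hence
$$t\,\partial_tu=\phi(t\,\partial_hu)\quad\text{almost everywhere},\qquad u(0,\cdot)=\psi.\tag{5}$$
To solve (5), define
$$U(t,h)=\inf_{\gamma\ge0}L(\gamma;t,h),\qquad L(\gamma;t,h)=\psi(\gamma)+(h-\gamma)\psi'(\gamma)+\int_0^{t\psi'(\gamma)}\frac{\phi(s)}s\,ds .$$
Writing $v=\psi'(\gamma)\in(0,\rho]$, we have for $t>0$
$$\partial_hL=v,\qquad t\,\partial_tL=\phi(tv),\qquad\partial_\gamma L=\psi''(\gamma)\Big(h-\gamma+\frac{\phi(tv)}v\Big).\tag{6}$$
The last expression is negative at $\gamma=0$ and positive for $\gamma>h+td_*$. So the infimum is attained, and every minimizer is a stationary point in $(0,h+td_*]$.

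**Lemma 4.** *We have $u=U$. Consequently $u_n\to U$ along the whole sequence.*

*Proof.* By (6), $U$ is Lipschitz. It is concave and nondecreasing in $h$, as an infimum of increasing affine functions. Also $U(0,\cdot)=\psi$, since $\psi$ is the infimum of its tangent lines. At an interior point where $U$ is differentiable, its gradient equals that of $L(\gamma;\cdot,\cdot)$ for any minimizer $\gamma$, because that function touches $U$ from above. By (6), $U$ therefore solves (5).

Put $\Delta=|u-U|$. Subtracting the two equations gives $\partial_t\Delta=c\,\partial_h\Delta$ almost everywhere, where, using right derivatives throughout,
$$c(t,h)=\int_0^1\phi'\big(t\theta\,\partial_hu+t(1-\theta)\,\partial_hU\big)\,d\theta\in[0,d_*].$$
Since $\phi$, $u(t,\cdot)$ and $U(t,\cdot)$ are concave, $c$ is nondecreasing in $h$.

The function $\mathcal E(t)=\int_0^\infty\Delta e^{-h}dh$ is Lipschitz. For almost every $t$, Stieltjes integration by parts in $h$ gives
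$$\mathcal E'(t)=\int_0^\infty c\,e^{-h}\partial_h\Delta\,dh=-c(t,0+)\Delta(t,0)-\int_{(0,\infty)}\Delta e^{-h}\,dc+\int_0^\infty c\,\Delta e^{-h}dh\le d_*\mathcal E(t).$$
Since $\mathcal E(0)=0$, Grönwall's inequality gives $\mathcal E\equiv0$. By continuity, $u=U$. ∎

**Proof of (a).** By (4) and (6), the stationary points of $L(\cdot;1,0)$ correspond exactly to the fixed points. At such a point $\phi(v)=\gamma v<1$, so (3) gives $\phi(s)/s=-R(s)$ for $0<s\le v$. Thus $L(\gamma;1,0)=2i_{\rm RS}(v,\gamma)$ there. It follows that $\frac12U(1,0)$ is the minimum of $i_{\rm RS}$ over fixed points.

By Lemma 4, $\mathbb Ei_n=\frac12u_n(1,0)$ converges to this minimum. By (1), $\operatorname{Var}i_n\le K/n^2$. Chebyshev's inequality and Borel–Cantelli give almost sure convergence. ∎

## 5. The MMSE and the TAP equations

Assume that the minimizer $(v_*,\gamma_*)$ is unique, and take $N=M$. We first prove (b) and (c) in expectation over $O$.

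### 5.1. Part (b) in expectation

As $(t,h)\to(1,0)$, the minimizers of $L(\cdot;t,h)$ stay bounded, so they converge to $\gamma_*$. The increment $U(t,h)-U(1,0)$ lies between the increments of $L(\gamma;\cdot,\cdot)$ for the minimizers at the two endpoints. Hence (6) shows that the following derivatives exist, the second being a right derivative:
$$\partial_tU(1,0)=\phi(v_*)=\gamma_*v_*,\qquad\partial_hU(1,0)=v_*.\tag{7}$$
By Lemma 3, every limit point $v$ of $\mathbb E\operatorname{tr}C$ satisfies $\phi(v)=\phi(v_*)<1$. Therefore $\mathbb E\operatorname{tr}C\to v_*$. For $\nu=\pi$, this says $\mathbb E\operatorname{mmse}_n\to v_*$.

### 5.2. Part (c) in expectation

Write $\gamma=\gamma_*$, $f=f(\cdot,\gamma)$ and $J=M-\gamma$. The first coordinate of the argument of $f$ in (c) is $T/\gamma$, where $T=(b-J\hat x)_1$. We show that $T/\gamma$ behaves like the scalar channel's observation of $x_1$.

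*Step 1: for each of the three laws $\nu$,*
$$\mathbb E(JCJ)_{11}=\mathbb EJ_{11}+o(1).\tag{8}$$
By Section 5.1, Lemma 2 applies at $(1,0)$ with both $H=M$ and $H=I$. Together with (7), it gives $\operatorname{tr}C\to v_*$, $\operatorname{tr}(JC)\to0$ and $\|C\|/n\to0$ in $L^2$. The $(1,1)$ entry of (2) with $P=J$ reads
$$\mathbb E\big[\operatorname{tr}(JC)\,(1-(JC)_{11})-\operatorname{tr}(C)\,(J-JCJ)_{11}\big]=\tfrac1n\mathbb E(JC[J,C])_{11}.$$
For a bounded vector $a$ depending only on $O$, we have $\mathbb E(a^\top Ca)^2\le\mathbb E(a\cdot x)^4\le K$. So $C_{11}$ and $(JCJ)_{11}$ are bounded in $L^2$, and by Cauchy–Schwarz so is $(JC)_{11}$. Moreover,
$$|(JC[J,C])_{11}|\le K\big(|Ce_1|^2+|CJe_1|^2\big)\le K\|C\|\big(C_{11}+(JCJ)_{11}\big).$$
Hence $v_*\,\mathbb E(J-JCJ)_{11}\to0$, which proves (8).

*Step 2: revealing $x_1$ hardly changes $T$.* Put $\zeta=(M^{1/2}z)_1$ and
$$W=(b-Jx)_1=\gamma x_1+\zeta.$$
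Then $T=\mathbb E[W\mid O,b]$ and $\mathbb E(W-T)^2=\mathbb E(JCJ)_{11}$.

The vector $b^0=b-x_1Me_1$ is the observation in the model with $\nu=\delta_0$, and $(O,b^0,\zeta)$ is independent of $x_1$. Therefore
$$\mathbb E[W\mid O,b,x_1]=\gamma x_1+S,\qquad S:=\mathbb E[\zeta\mid O,b^0].$$
The variable $S$ is independent of $x_1$, and its law does not depend on $\nu$. Applying (8) with $\delta_0$ gives $\mathbb E(\zeta-S)^2=\mathbb EJ_{11}+o(1)$. By Pythagoras and (8), for each $\nu$,
$$\mathbb E(T-\gamma x_1-S)^2=\mathbb E(W-T)^2-\mathbb E(\zeta-S)^2\to0.\tag{9}$$
Likewise, $\mathbb ES^2=\mathbb E\zeta^2-\mathbb E(\zeta-S)^2=\mathbb E(M-J)_{11}+o(1)\to\gamma$.

*Step 3: $S$ is asymptotically Gaussian.* Choose $\nu=\mathcal N(0,\rho)$. Given $O,x_2,\dots,x_n$, the centered variable $\zeta-x_1/\rho$ and the vector $b$ are jointly Gaussian, with covariance $Me_1-Me_1=0$. Hence $\mathbb E[\zeta-x_1/\rho\mid O,b]=0$. For every real $\theta$, it follows that
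$$\mathbb E\big[(S-x_1/\rho)e^{\mathrm i\theta T}\big]=\mathbb E\big[(\zeta-x_1/\rho)e^{\mathrm i\theta T}\big]=0.$$
Replace $T$ by $\gamma x_1+S$ using (9), and integrate out the independent Gaussian $x_1$. This gives
$$\mathbb E\big[(S-\mathrm i\theta\gamma)e^{\mathrm i\theta S}\big]\to0.$$
Since $S$ is bounded in $L^2$, the characteristic function $\chi$ of any subsequential limit satisfies $\chi'(\theta)=-\gamma\theta\chi(\theta)$. So $S$ converges in law to $\mathcal N(0,\gamma)$. As $\mathbb ES^2\to\gamma$, it also converges in the Wasserstein distance $W_2$.

*Step 4: conclusion.* Return to $\nu=\pi$. Since $f$ is Lipschitz, (9) and Step 3 give
$$\mathbb E\big(x_1-f(T/\gamma)\big)^2\to\operatorname{mmse}(\gamma)=v_*.$$
The law of $M$ is invariant under conjugation by every orthogonal matrix, because $D^\top D$ commutes with a coordinate reflection. The coordinates are therefore exchangeable, and $\mathbb E(x_1-\hat x_1)^2=\mathbb E\operatorname{tr}C\to v_*$. As $T$ is a function of $(O,b)$, Pythagoras gives
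$$\mathbb E\operatorname{tap}_n=\mathbb E\big(\hat x_1-f(T/\gamma)\big)^2=\mathbb E\big(x_1-f(T/\gamma)\big)^2-\mathbb E(x_1-\hat x_1)^2\to0.$$

### 5.3. Almost sure convergence

Let $F_n(O)=\frac1n\mathbb E[|r|^2\mid O]$ be either $\operatorname{mmse}_n$ or $\operatorname{tap}_n$. Thus $r=x-\hat x$ or $r=\hat x-f((b-J\hat x)/\gamma)$, with $b=A^\top y$. In both cases $\mathbb E[|r|^4\mid O]\le Kn^2$. We claim that for deterministic sequences,
$$\|O_n-O_n'\|_F\to0\quad\Longrightarrow\quad F_n(O_n)-F_n(O_n')\to0.\tag{10}$$

Let $A,A'$ be the two designs. The relative entropy between the two laws of $(x,y)$ is $\frac\rho2\|A-A'\|_F^2\to0$. By Pinsker's inequality, their total variation distance $\eta_n$ tends to $0$. Couple them so that $(x,y)=(x',y')$ with probability $1-\eta_n$.

By the triangle inequality, the two posteriors satisfy $\mathbb E\,d_{TV}(p_y,p_y')\le2\eta_n$. So $d_{TV}(p_y,p'_{y'})\to0$ in probability. By Cauchy–Schwarz,
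$$|\hat x-\hat x'|^2\le2\,d_{TV}(p_y,p'_{y'})\int|\sigma|^2\,d(p_y+p'_{y'}),$$
and the integral has mean $2\rho n$. Hence $|\hat x-\hat x'|/\sqrt n\to0$ in probability.

Also $\|J-J'\|\to0$, and $|b-b'|\le\|O_n-O_n'\|\,|b|$ when $y=y'$. Thus $|r-r'|/\sqrt n\to0$ in probability. The fourth-moment bound upgrades this to $L^2$, which proves (10).

Let $a_n$ be a median of $F_n$. The sets $\{F_n\le a_n\}$ and $\{F_n\ge a_n\}$ each have probability at least $1/2$. By (T4), applied to the distance functions, and Borel–Cantelli, the Frobenius distance from $O$ to each set tends to $0$ almost surely. By (10), $F_n-a_n\to0$ almost surely. Since $F_n$ is uniformly bounded, also $\mathbb EF_n-a_n\to0$. Sections 5.1 and 5.2 now give (b) and (c). ∎

## 6. High temperature: proof of (d)

We have $\partial_rf(r,\gamma)=\gamma\operatorname{Var}(\mathsf X\mid\mathsf Y=r)\in[0,\gamma V]$, so $f(\cdot,\gamma)$ is Lipschitz. By (T1), $|\operatorname{mmse}'|\le V^2$.

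For $s$ in the domain of $R$, put $k(\lambda)=1/(G^{-1}(s)+\lambda)$, so that $\int k\,d\mu=s$. On the support of $\mu$,
$$|k(\lambda)-s|=\Big|\int(\lambda'-\lambda)k(\lambda)k(\lambda')\,d\mu(\lambda')\Big|\le(d_+-d_-)\,s\,k(\lambda).$$
Therefore
$$R'(s)=\frac1{s^2}-\frac1{\int k^2d\mu}=\frac{\int(k-s)^2d\mu}{s^2\int k^2d\mu}\in\big[0,(d_+-d_-)^2\big].$$
Any two fixed points thus satisfy
$$|v-v'|\le V^2|\gamma-\gamma'|\le V^2(d_+-d_-)^2|v-v'|,$$
so they coincide. A fixed point exists by (a). This completes the proof of the Theorem. ∎

**Remark.** Even without high temperature, the hypothesis of (b) holds at all but countably many signal-to-noise ratios. Replacing $A$ by $\sqrt tA$ replaces $L(\cdot;1,0)$ by $L(\cdot;t,0)$. By Lemma 4, $U(\cdot,0)$ is concave, hence differentiable outside a countable set. At a point of differentiability, (6) shows that every minimizer satisfies $t\,\partial_tU(t,0)=\phi(tv)=\gamma v<1$. This determines $v$ and $\gamma$.
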